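\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{mythe}{Theorem}[section]
\newtheorem{lem}[mythe]{Lemma}
\newtheorem{mydef}[mythe]{Definition}
\newtheorem{cor}[mythe]{Corollary}
\newtheorem{pro}[mythe]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\varepsilon}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\vN}{\mathcal{L}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}

\title[A Non-Amenable Factor without Free Group Subfactors]{A Non-Amenable $II_1$ Factor without Free Group Subfactors}
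\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Von Neumann's problem for $II_1$ factors asks whether every non-amenable $II_1$ factor contains the free group factor $\vN(F_2)$. We show that the answer is negative. We construct a non-amenable ICC group $\Lambda$ on three generators such that every von Neumann algebra which embeds into both $\vN(\Lambda)$ and $\vN(F_2)$ is amenable. This remains true when $\vN(\Lambda)$ is tensored with the hyperfinite $II_1$ factor. The result follows from an inequality in $C^*_r(\Lambda)\otimes_{\max}C^*_r(F_2)$ that passes to completely positive retracts. To obtain the inequality, we repeatedly replace free generators by unitary matrices over a larger free group. Each replacement nearly preserves reduced norms, but allows the two halves of a long product to be interchanged.
\end{abstract}

\maketitle

\tableofcontents

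\section*{Introduction}

A group that contains the free group $F_2$ is not amenable. Whether the converse holds was known as von Neumann's problem, until Ol'shanskii found a counterexample \cite{olshanskii}. Connes' theorem \cite{connes} identifies the hyperfinite factor $\cR$ as the only amenable $II_1$ factor with separable predual, and it leads to the analogous question for factors: does every non-amenable $II_1$ factor contain the free group factor $\vN(F_2)$? Counterexamples for groups do not decide this question, since the unitaries in a group factor need not resemble group elements. In fact, Gaboriau and Lyons \cite{GL} proved that $\vN(\bZ\wr G)$ contains $\vN(F_2)$ for every countable non-amenable group $G$, even when $G$ has no free subgroup. Their work was extended to Bernoulli extensions of equivalence relations by Bowen, Hoff and Ioana \cite{BHI}. Moreover, the ultrapower of any $II_1$ factor contains $\vN(F_2)$ \cite{popa}, so finitely many moments can never provide an obstruction. To our knowledge, the question has remained open, both in general and for group factors.

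Our main result is a negative answer. There is a non-amenable ICC group $\Lambda$ on three generators such that $\vN(\Lambda)\overline{\otimes}\cR$ contains no copy of $\vN(F_2)$, and no copy of any non-amenable von Neumann subalgebra of $\vN(F_2)$ (see Theorem \ref{main}). It follows that $C^*_r(F_2)$ does not embed into $C^*_r(\Lambda)$. The obstruction is the inequality
$$\Big\|\sum_{j=1}^n y_j\otimes v_j\Big\|_{\max}\leq n^{3/4}\,\Big\|\sum_{j=1}^n v_j\otimes\overline{v_j}\Big\|_{\min}^{1/4},$$
which we prove for all contractions $y_j\in M_d(C^*_r(\Lambda))$ and $v_j\in C^*_r(F_2)$.

The strategy has parallels in Harris' work on Kirchberg's conjecture \cite{harris}. There, free generators are sent to unitary matrices, tensor norms are tested on the finite-dimensional span of the generators, and the outcome is carried along completely positive retractions. We use a tensor norm inequality to rule out a retraction. We also need different unitary matrices. Ours record a path in a finite graph, as in the Magnus embedding \cite{magnus}, except that each small ball keeps its own record in its own free group. Records in different balls commute, which lets us interchange the halves of a long product. The record in a single ball is free, which keeps reduced norms small by Haagerup's inequality \cite{haagerup79}. We use Margulis' graphs of large girth \cite{margulis}. Limit constructions that pass through deeper and deeper subgroups of finite index appear in \cite{OO}, and the control of norms along our limit is a form of strong convergence in the sense of \cite{HT}. Partial commutation has been used before to tell algebras apart from their free counterparts, for instance in \cite{BCKW}.

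Section $\S1$ collects the facts that we quote and introduces the inequality above as a property of $C^*$-algebras. Section $\S2$ contains norm estimates on free groups. In Section $\S3$ we define the homomorphisms used in the construction and estimate their effect on reduced norms, and in Section $\S4$ we show how they reverse products. We pass to the limit in Section $\S5$. The consequences for von Neumann algebras are drawn in Section $\S6$.

\section{Group Algebras, Amenability and Retracts}

We begin with notation and some known results; a general reference is \cite{BO}. For a discrete group $G$, we regard $\bC G\subseteq C^*_r(G)\subseteq\vN(G)$ as acting on $\ell^2(G)$ by left convolution, and we write $\tau$ for the canonical trace. An unadorned norm on $M_d(\bC G)$ is always the reduced norm. It does not change if $G$ is replaced by a larger group. For $x\in\bC G$, the $\ell^2$-norm satisfies $\|x\|_2\leq\|x\|$. For $x\in M_d(\bC G)$, the numbers
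$$\|x\|_{2N}=\big((\tr\otimes\tau)((x^*x)^N)\big)^{1/2N},$$
where $\tr$ is the normalized trace, increase to $\|x\|$ as $N\to\infty$.

An infinite group is \textbf{ICC} if all of its non-trivial conjugacy classes are infinite; in this case $\vN(G)$ is a $II_1$ factor. The algebra $\vN(G)$ is amenable if and only if $G$ is. If $G$ is amenable, then $\|g_1+\cdots+g_n\|=n$ for all $g_1,\dots,g_n\in G$. On the other hand, the generators $a,b$ of $F_2$ satisfy $\|a+a^{-1}+b+b^{-1}\|=2\sqrt3$.

By an \textbf{embedding} of von Neumann algebras we mean an injective normal $*$-homomorphism. It is not required to be unital or to preserve a trace. For elements $v_1,\dots,v_n$ of a $C^*$-algebra $\cA$, we set
$$\kappa(v)=\Big\|\sum_{j=1}^n v_j\otimes\overline{v_j}\Big\|_{\cA\otimes_{\min}\overline{\cA}},$$
where $\overline{\cA}$ is the complex conjugate algebra. This number is preserved by injective $*$-homomorphisms. For group algebras we identify $\overline{\cA}$ with $\cA$, so that $\overline{v}$ is obtained by conjugating the coefficients of $v$. Note that $\kappa(\overline v)=\kappa(v)$.

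\begin{mythe}
\emph{(Connes, \cite{connes}; Haagerup, \cite[Lemma 2.2]{haagerup85})}
\label{connes}
A finite von Neumann algebra $\cN$ is amenable if and only if $\kappa(u)=n$ for every non-zero central projection $z\in\cN$, every $n$, and all unitaries $u_1,\dots,u_n$ of $\cN z$.
\end{mythe}

\begin{mythe}
\emph{(De Canni\`ere-Haagerup, \cite{DCH})}
\label{multipliers}
There is a sequence of finitely supported functions on $F_2$, converging pointwise to $1$, whose Fourier multipliers are normal complete contractions on $\vN(F_2)$.
\end{mythe}

The following property is the subject of the paper.

\begin{mydef}
A unital $C^*$-algebra $\cA$ has \textbf{property} $\fF$ if
\begin{equation}\label{propF}
\Big\|\sum_{j=1}^n y_j\otimes v_j\Big\|_{M_d(\cA)\otimes_{\max}C^*_r(F_2)}\leq n^{3/4}\kappa(v)^{1/4}
\end{equation}
for all $d,n\in\bN$ and all contractions $y_1,\dots,y_n\in M_d(\cA)$ and $v_1,\dots,v_n\in C^*_r(F_2)$.
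\end{mydef}

We abbreviate ``unital completely positive'' to ``ucp''. As in \cite{harris}, $\cA$ is a \textbf{retract} of $\cB$ if $\id_{\cA}$ factors through $\cB$ by ucp maps. For example, if $G_0$ is a subgroup of $G$, then $C^*_r(G_0)$ is a retract of $C^*_r(G)$ by way of the conditional expectation. We will use the following approximate version of the retract argument of \cite{harris}.

\begin{lem}
\label{retract}
Suppose that $\psi_i:\cA\to M_{N_i}(\cB_i)$ and $\chi_i:M_{N_i}(\cB_i)\to\cA$ are ucp maps with $\|\chi_i\psi_i(x)-x\|\to0$ for all $x\in\cA$. If each $\cB_i$ has property $\fF$, then so does $\cA$.
\end{lem}

\begin{proof}
We apply the maps entrywise to matrices. The map $\chi_i\otimes\id$ is contractive for the maximal tensor norms \cite[Theorem 3.5.3]{BO}, and each $\psi_i(y_j)$ is a contraction in $M_{dN_i}(\cB_i)$. Hence
$$\Big\|\sum_j\chi_i\psi_i(y_j)\otimes v_j\Big\|_{\max}\leq\Big\|\sum_j\psi_i(y_j)\otimes v_j\Big\|_{\max}\leq n^{3/4}\kappa(v)^{1/4}.$$
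Taking the limit in $i$ gives \eqref{propF}.
\end{proof}

\section{Norm Estimates on Free Groups}

The first two lemmas are standard, and we include their short proofs. The first is a variant of Finner's inequality \cite{finner}.

\begin{lem}
\label{finner}
Let $t_1,\dots,t_s$ be variables ranging over countable sets. Let $u_1,\dots,u_k$ be non-negative functions, each of a specified subfamily of the variables, and suppose that every variable belongs to at least two of the subfamilies. Then
$$\sum_{t_1,\dots,t_s}\ \prod_{i=1}^k u_i\leq\prod_{i=1}^k\|u_i\|_2,$$
where $\|u_i\|_2$ is computed in the variables of $u_i$.
\end{lem}

\begin{proof}
Sum over $t_s$ first. Apply the Cauchy-Schwarz inequality to two of the functions involving $t_s$, and bound any others that involve $t_s$ by their $\ell^2$-norms in $t_s$. The effect is to replace each function involving $t_s$ by its $\ell^2$-norm in that variable. The claim follows by induction on $s$.
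\end{proof}

\begin{lem}
\emph{(Haagerup, \cite{haagerup79})}
\label{haagerup}
Let $F$ be a free group of finite rank, and let $X_w\in\cB(\cH)$ for each $w\in F$ of length at most $l$. Then
$$\Big\|\sum_w w\otimes X_w\Big\|_{\min}\leq(l+1)^{3/2}\Big(\sum_w\|X_w\|^2\Big)^{1/2}.$$
\end{lem}

\begin{proof}
Taking pointwise norms of vectors in $\ell^2(F;\cH)$ shows that the left side is at most $\|\sum_w\|X_w\|\,w\|$. Haagerup's inequality states that $\|f\|\leq(j+1)\|f\|_2$ whenever $f$ is supported on the words of length $j$. Sum over $0\leq j\leq l$ and use the Cauchy-Schwarz inequality.
\end{proof}

If $(v_\alpha)_{\alpha\in I}$ are unitaries, then the matrix $(v_\alpha v_\beta)_{\alpha,\beta}$ is a column times a row, and its norm is $|I|$. Over a free group, reversing the order of the factors in each entry can make the norm much smaller.

\begin{pro}
\label{transpose}
Let $(v_\alpha)_{\alpha\in I}$ be a finite family in $\bC F_2$, supported on words of length at most $l$. Define $V:\ell^2(I)\to\ell^2(F_2)$ by $V\delta_\alpha=v_\alpha$. Let $W\in M_I(C^*_r(F_2))$ have the entry $v_\beta v_\alpha$ in row $\alpha$ and column $\beta$. Then
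$$\|W\|\leq2(l+1)^4\,\|V\|\,\|V\|_{HS},$$
where $\|\cdot\|_{HS}$ is the Hilbert-Schmidt norm.
\end{pro}

\begin{proof}
Let $(\xi_\alpha)$ and $(\eta_\beta)$ be finitely supported unit vectors in $\ell^2(I\times F_2)$, and put
$$A(h,x)=\sum_\alpha v_\alpha(h)\overline{\xi_\alpha(x)},\qquad B(g,y)=\sum_\beta v_\beta(g)\eta_\beta(y).$$
Then $\|A\|_2\leq\|V\|$ and $\|B\|_2\leq\|V\|$, and
\begin{equation}\label{quadrilateral}
\sum_{\alpha,\beta}\langle v_\beta v_\alpha\eta_\beta,\xi_\alpha\rangle=\sum_{ghy=x}A(h,x)B(g,y).
\end{equation}
Let $\nu(g)$, $\xi(x)$ and $\eta(y)$ be the $\ell^2(I)$-norms of $(v_\alpha(g))_\alpha$, $(\xi_\alpha(x))_\alpha$ and $(\eta_\beta(y))_\beta$. Then $\|\nu\|_2=\|V\|_{HS}$ and $\|\xi\|_2=\|\eta\|_2=1$, while
$$|A(h,x)|\leq\nu(h)\xi(x),\qquad|B(g,y)|\leq\nu(g)\eta(y).$$

Suppose that $ghy=x$ and $|g|,|h|\leq l$. Reduce $gh$ first, and then cancel the result against $y$. According to whether the second cancellation reaches the letters of $g$, we obtain one of the factorizations
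\begin{align*}
\text{(i)}\quad&g=ac,& h&=c^{-1}eb,& y&=b^{-1}z,& x&=aez,\\
\text{(ii)}\quad&g=aec,& h&=c^{-1}b,& y&=b^{-1}e^{-1}z,& x&=az.
\end{align*}
Here every displayed product is reduced, and $a,b,c,e$ have length at most $l$.

Fix the case and the lengths of $a,b,c,e$; there are at most $2(l+1)^4$ choices. Each of $g,h,y,x$ now determines its own factors. We regard a function of these words as a function of their factors, equal to $0$ when a product is not reduced. This does not increase $\ell^2$-norms.

In case (i), we bound the summand of \eqref{quadrilateral} by $\nu(h)\,\xi(x)\,|B(g,y)|$. These three functions involve the variables $\{c,e,b\}$, $\{a,e,z\}$ and $\{a,c,b,z\}$, respectively. Every variable occurs twice, so Lemma \ref{finner} bounds the sum by $\|V\|_{HS}\|V\|$. In case (ii), we use $\nu(g)\,\eta(y)\,|A(h,x)|$. The variables are now $\{a,e,c\}$, $\{b,e,z\}$ and $\{c,b,a,z\}$, and we obtain the same bound.
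\end{proof}

\section{The Homomorphisms $\Phi_L$}

A \textbf{monomial group} is a group of the form $G=F^K\rtimes\Sym(K)$, where $K\in\bN$ and $F$ is free on a finite set $S$ with $|S|\geq2$. Equivalently, $G$ consists of the $K\times K$ unitary matrices over $C^*(F)$ that have one non-zero entry in each row and column, with these entries lying in $F$. For $g=(w_1,\dots,w_K)\sigma\in G$, we let $|g|$ be the largest word length of an entry $w_\omega$. This is a symmetric and subadditive function, and the sets $B_L=\{g\in G:|g|\leq L\}$ are finite.

We fix a monomial group $G$ for this section and the next. For each $L\in\bN$ we will define another monomial group $G'$ and a homomorphism $\Phi_L:G\to G'$. The dependence on $L$ of the auxiliary objects is suppressed.

\begin{lem}
\emph{(Margulis, \cite{margulis})}
\label{girth}
There is a constant $c>0$, depending only on $G$, with the following property. For every $L\in\bN$, there is a finite quotient $Q$ of $F$ in which no non-trivial element of length at most $20L$ becomes trivial, and for which the group $H=Q^K\rtimes\Sym(K)$ has order at most $e^{cL}$.
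\end{lem}

\begin{proof}
Realize $F$ as a subgroup of $SL_2(\bZ)$, and let $C\geq2$ be an integer bounding the operator norms of the elements of $S^{\pm1}$. If $|w|\leq20L$, then the entries of $w-1$ have modulus at most $C^{20L}+1$. We may therefore take $Q$ to be the image of $F$ modulo $C^{20L}+2$. Its order is at most $(C^{20L}+2)^4$.
\end{proof}

We denote the quotient maps $F\to Q$ and $G\to H$ by a dot. Let $X$ be the disjoint union of $K$ copies of the Cayley graph of $Q$. Its vertices are the pairs $(q,\omega)$ with $q\in Q$ and $1\leq\omega\leq K$, and for each $s\in S$ there is an edge labelled $s$ from $(q,\omega)$ to $(q\dot s,\omega)$. The group $H$ acts faithfully on $X$, preserving labels, by
$$(q_1,\dots,q_K)\sigma\cdot(q,\omega)=(q_{\sigma(\omega)}q,\sigma(\omega)).$$
We regard $H$ as a subgroup of the symmetric group $\Sym(X)$ of the vertex set. By Lemma \ref{girth}, every ball of radius $5L$ in $X$ is an isometrically embedded tree. A \textbf{segment} is an oriented path in $X$, of length at most $L$, that does not backtrack. Segments are geodesics, and two segments are either disjoint or meet in a subpath.

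Put $r=\lfloor\sqrt L\rfloor$, and let $U_z$ be the ball of radius $r$ about the vertex $z$. There is a unique label-preserving isomorphism from $U_z$ onto the ball of radius $r$ about $1$ in the Cayley tree of $F$ that sends $z$ to $1$. Let $F'$ be the free group on the edges of the latter ball. In this way each edge of $U_z$ corresponds to a generator of $F'$, and the reversed edge corresponds to its inverse. We set
$$D=(F')^X,\qquad G'=D\rtimes\Sym(X).$$

The \textbf{record} of a path $P$ in $X$ is the element $\theta(P)\in D$ whose coordinate $\theta(P)_z$ is the product, in order, of those edges of $P$ that lie in $U_z$. Records multiply when paths are concatenated, and they are unchanged when a backtrack is removed. Paths in different components have commuting records, and $\theta(qP)=q\theta(P)q^{-1}$ for $q\in H$.

For $g=(w_1,\dots,w_K)\sigma\in G$, let $P_\omega(g)$ be the path that starts at $(1,\omega)$ and is labelled by the reduced word $w_\omega$. We define
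$$\theta(g)=\prod_{\omega=1}^K\theta(P_\omega(g)),\qquad\Phi_L(g)=\theta(g)\,\dot g.$$
Up to backtracking, $P_\omega(gh)$ is $P_\omega(g)$ followed by $\dot gP_{\sigma^{-1}(\omega)}(h)$. Thus $\theta(gh)=\theta(g)\,\dot g\theta(h)\dot g^{-1}$, and $\Phi_L:G\to G'$ is a homomorphism. It is immediate from the construction that
\begin{equation}\label{lengths}
|\Phi_L(g)|\leq|g|\ \text{ for all }g\in G,\quad\text{and}\quad\Phi_L\text{ is injective on }B_L.
\end{equation}

We will study products of a fixed number $k$ of elements of $B_L$. For $\bg=(g_1,\dots,g_k)\in B_L^k$, write $\theta(\bg)=\theta(g_1\cdots g_k)$ and $\dot{\bg}=\dot g_1\cdots\dot g_k$. The segments of $\bg$ are the $Kk$ paths $\dot g_1\cdots\dot g_{i-1}P_\omega(g_i)$. Each component of $X$ contains one of them for each $i$. These $k$ segments join to form a path, which we call the \textbf{route} of $\bg$ in that component. The element $\theta(\bg)$ is the product of the records of the $K$ routes.

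In what follows, $o(L)$ denotes a function of $L$ that is independent of the coefficients and subsets being considered. It may depend on $G$ and $k$, and on the radius $R$ when one has been fixed.

\begin{lem}
\label{key}
Fix $k\in\bN$. Let $f_1,\dots,f_k\in\bC G$ be supported in $B_L$, and put $f(\bg)=f_1(g_1)\cdots f_k(g_k)$. Let $(A_p)_p$ be a finite family of subsets of $B_L^k$ such that each $\bg$ belongs to at most $\Delta$ of them. Then
$$\sum_p\Big\|\sum_{\bg\in A_p}f(\bg)\theta(\bg)\Big\|^2\leq\Delta\,e^{o(L)}\prod_{i=1}^k\|f_i\|_2^2.$$
\end{lem}

\begin{proof}
For $E\subseteq B_L^k$, write $N(E)=\|\sum_{\bg\in E}f(\bg)\theta(\bg)\|$. We will treat edges that are crossed more than once by Lemma \ref{finner}, and edges that are crossed once by Lemma \ref{haagerup}.

A \emph{step} of $\bg$ is the position of a letter in one of the entries of one of the $g_i$; each step crosses an edge of $X$. The \emph{pattern} of $\bg$ consists of the following data:
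\begin{itemize}
\item the permutation parts of $g_1,\dots,g_k$ and the lengths of their entries, and
\item the pairs of steps that cross the same edge, together with their relative directions.
\end{itemize}
Since any two of the $Kk$ segments are disjoint or meet in a subpath, the number of patterns is bounded by a polynomial in $L$.

Fix a pattern. It divides the steps into classes, according to the edge that they cross. Call a step \emph{single} if it is alone in its class, and call the other classes \emph{repeated}. The letter at one step of a class determines the letters at the other steps. Let $\mu$ denote a choice of one letter of $S^{\pm1}$ for each repeated class, and let $E_\mu$ be the set of tuples with the given pattern and with these letters.

Let $\mu_i$ be the part of $\mu$ that concerns $g_i$. Let $u_i(\mu_i)$ be the $\ell^2$-norm of $f_i$ on the set of elements having the permutation, the lengths and the letters that the pattern and $\mu_i$ prescribe for $g_i$. Then
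$$\|u_i\|_2\leq\|f_i\|_2\quad\text{and}\quad\|f\|_{\ell^2(E_\mu)}\leq\prod_{i=1}^k u_i(\mu_i).$$
The segments coming from one $g_i$ are geodesics in distinct components, so they never cross an edge twice. Hence every repeated class involves at least two values of $i$, and Lemma \ref{finner} gives
\begin{equation}\label{repeated}
\sum_\mu\|f\|_{\ell^2(E_\mu)}\leq\prod_{i=1}^k\|f_i\|_2.
\end{equation}

We next show that
\begin{equation}\label{single}
N(E)\leq e^{o(L)}\|f\|_{\ell^2(E)}\quad\text{whenever }E\subseteq E_\mu.
\end{equation}
The single steps of each segment form at most $k$ intervals. Cut these intervals into \emph{runs} of at most $r$ consecutive steps, in a way that depends only on the pattern. This can be done with $J\leq Kk(L/r+k)$ runs in total. Number the runs so that those on each route appear in their natural order. We split $E$ into $(2|S|)^J=e^{o(L)}$ subsets according to the first letters of the runs. By the triangle inequality, we may assume that these first letters are constant on $E$.

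Put $C=(kL+1)^{3/2}$. We prove, by downward induction on $j$, that
$$N(E')\leq C^{J-j}\|f\|_{\ell^2(E')}$$
for every $E'\subseteq E$ on which all letters of the first $j$ runs are constant. If $j=J$, then $E'$ has at most one element, and there is nothing to prove.

Suppose that $j<J$. All letters that precede run $j+1$ on its route are constant on $E'$. Therefore the initial vertex $z$ of this run and its first edge $e$ are the same for all $\bg\in E'$. The run lies in $U_z$, so its edges appear consecutively in the unreduced word defining $\theta(\bg)_z$. None of these edges appears elsewhere in that word, in either direction. They consequently survive free reduction, and they can be read off from the reduced word, starting at the unique occurrence of $e$. It follows that all letters of run $j+1$ are constant on each of the sets
$$E'_w=\{\bg\in E':\theta(\bg)_z=w\},\qquad w\in F',\ |w|\leq kL.$$
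These sets partition $E'$. Separate the coordinate $z$ to write $C^*_r(D)=C^*_r(F')\otimes_{\min}C^*_r((F')^{X\setminus\{z\}})$. Then the sum defining $N(E')$ has the form $\sum_w w\otimes X_w$, with $\|X_w\|=N(E'_w)$. By Lemma \ref{haagerup} and the inductive hypothesis,
$$N(E')\leq C\Big(\sum_wN(E'_w)^2\Big)^{1/2}\leq C^{J-j}\|f\|_{\ell^2(E')}.$$
This completes the induction. Since $J=O(\sqrt L)$, we have $C^J=e^{o(L)}$, and \eqref{single} follows.

Finally, Minkowski's inequality and \eqref{single} give
\begin{align*}
\Big(\sum_pN(A_p)^2\Big)^{1/2}&\leq\sum_{\text{patterns}}\sum_\mu\Big(\sum_pN(A_p\cap E_\mu)^2\Big)^{1/2}\\
&\leq\Delta^{1/2}e^{o(L)}\sum_{\text{patterns}}\sum_\mu\|f\|_{\ell^2(E_\mu)}.
\end{align*}
The lemma now follows from \eqref{repeated} and the bound on the number of patterns.
\end{proof}

The homomorphism $\Phi_L$ does not depend on $k$. We may therefore absorb the order of $H$ by taking $k$ to be large.

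\begin{pro}
\label{norms}
Let $R\in\bN$ and $\ee>0$. For all sufficiently large $L$, we have $\|\Phi_L(x)\|\leq(1+\ee)\|x\|$ for every $x\in\bC G$ supported in $B_R$.
\end{pro}

\begin{proof}
Choose $k$ with $e^{cR/2k}<1+\ee$, and put $m=\lfloor L/2R\rfloor$. Let $f_1=\cdots=f_k=(x^*x)^m$. This element is supported in $B_L$, and its $\ell^2$-norm is at most $\|x\|^{2m}$. The sets $A_q=\{\bg:\dot\bg=q\}$, for $q\in H$, are disjoint. By the Cauchy-Schwarz inequality and Lemma \ref{key},
$$\|\Phi_L(x)\|^{2km}=\Big\|\sum_{q\in H}\Big(\sum_{\bg\in A_q}f(\bg)\theta(\bg)\Big)q\Big\|\leq|H|^{1/2}e^{o(L)}\|x\|^{2km}.$$
Since $|H|\leq e^{cL}$, taking roots gives $\|\Phi_L(x)\|\leq e^{cR/2k+o(1)}\|x\|$.
\end{proof}

\section{Reversing Products}

Two paths that stay far apart have commuting records. In general, the commutator of two records depends only on the places where the paths come close. We first show that these places can be described with very little information.

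Let $P$ and $P'$ be segments. If $d(P,P')>2r$, we say that their \textbf{contact} is empty. Otherwise, their contact is the pair $(I,I')$ of oriented subpaths in which $I$ consists of the vertices of $P$ within distance $2r+1$ of $P'$, and $I'$ consists of the vertices of $P'$ within distance $2r+1$ of $P$. These are indeed subpaths, because in a tree the distance to a subtree is convex along geodesics.

\begin{lem}
\label{contact}
For each non-empty contact $e$, the set of pairs of segments with contact $e$ is a product set $\cP_e\times\cP'_e$. Moreover, there is $\Delta_0=e^{o(L)}$ such that each segment belongs to at most $\Delta_0$ of the sets $\cP_e$, and to at most $\Delta_0$ of the sets $\cP'_e$.
\end{lem}

\begin{proof}
Suppose that $(P_1,P_1')$ and $(P_2,P_2')$ both have contact $(I,I')$. We must show that $(P_1,P_2')$ does too. All four segments lie in a ball of radius $4L$, so we may work in a tree. If $v\in I$, then the vertex of $P_i'$ nearest to $v$ belongs to $I'$. Thus
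$$d(v,P_1')=d(v,I')=d(v,P_2')\quad\text{for all }v\in I.$$
This common value is at most $2r+1$ on $I$, and it is at most $2r$ at some vertex of $I$.

If $P_1$ continues past an endpoint $v$ of $I$, then the value at $v$ must be $2r+1$. Since $d(\cdot,P_2')$ is convex along $P_1$, it exceeds $2r+1$ at all vertices beyond $v$. Hence $I$ is exactly the part of $P_1$ within distance $2r+1$ of $P_2'$. By symmetry, $I'$ is the part of $P_2'$ within distance $2r+1$ of $P_1$, which proves the first claim.

A non-empty contact is determined by the four endpoints of $I$ and $I'$. These lie within distance $2r+1$ of either segment. We may therefore take $\Delta_0=\big((L+1)(2|S|)^{2r+2}\big)^4$.
\end{proof}

The next proposition is the main point of the construction. Notice that the primed functions come second on the left side of \eqref{reversal} and first on the right side.

\begin{pro}
\label{reverse}
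Fix $k\in\bN$. For each $L$, there are finitely many $k$-linear maps $a_p,b_p:(\operatorname{span}B_L)^k\to\bC G'$ such that
\begin{equation}\label{reversal}
\Phi_L(f_1\cdots f_k\,f_1'\cdots f_k')=\sum_p a_p(f_1',\dots,f_k')\,b_p(f_1,\dots,f_k),
\end{equation}
and such that both $\sum_p\|a_p(f_1,\dots,f_k)\|^2$ and $\sum_p\|b_p(f_1,\dots,f_k)\|^2$ are at most
$$e^{cL+o(L)}\prod_{i=1}^k\|f_i\|_2^2.$$
Here $c$ is the constant of Lemma \ref{girth}, which does not depend on $k$.
\end{pro}

\begin{proof}
Fix $q,q'\in H$, and consider the tuples $\bg,\bh\in B_L^k$ with $\dot\bg=q$ and $\dot\bh=q'$. Put $\theta'(\bh)=q\theta(\bh)q^{-1}$ and
$$\gamma(\bg,\bh)=\theta(\bg)\theta'(\bh)\theta(\bg)^{-1}\theta'(\bh)^{-1}\in D.$$
Then
\begin{equation}\label{commute}
\Phi_L(g_1\cdots g_kh_1\cdots h_k)=\theta(\bg)\theta'(\bh)\,qq'=\gamma(\bg,\bh)\,\theta'(\bh)\,\theta(\bg)\,qq'.
\end{equation}
Let $P_{\omega,i}$ be the $i$-th segment of $\bg$ in the component $\omega$. Translate the segments of $\bh$ by $q$, and let $P'_{\omega,j}$ be the $j$-th translated segment in the component $\omega$. For $\iota=(\omega,i,j)$, let $e_\iota(\bg,\bh)$ be the contact of $P_{\omega,i}$ and $P'_{\omega,j}$.

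We claim that these $Kk^2$ contacts determine $\gamma(\bg,\bh)$. Let $z$ be a vertex in the component $\omega$. Then
$$\theta(\bg)_z=\theta(P_{\omega,1})_z\cdots\theta(P_{\omega,k})_z,\qquad\theta'(\bh)_z=\theta(P'_{\omega,1})_z\cdots\theta(P'_{\omega,k})_z.$$
The ball $U_z$ has diameter at most $2r$. It therefore meets both $P_{\omega,i}$ and $P'_{\omega,j}$ if and only if their contact $(I,I')$ is non-empty and $U_z$ meets both $I$ and $I'$. In that case,
$$P_{\omega,i}\cap U_z=I\cap U_z\quad\text{and}\quad P'_{\omega,j}\cap U_z=I'\cap U_z.$$
If this happens for no pair $(i,j)$, then one of $\theta(\bg)_z$ and $\theta'(\bh)_z$ is trivial, and $\gamma(\bg,\bh)_z=1$. If it happens for some pair, then every segment of either family that meets $U_z$ belongs to such a pair. The contacts then determine both $\theta(\bg)_z$ and $\theta'(\bh)_z$. This proves the claim.

For each family of contacts $\mathbf e=(e_\iota)_\iota$ that occurs, let $\gamma_{\mathbf e}$ be the corresponding commutator. We have the following identity in $\bC D$:
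$$\gamma(\bg,\bh)=\sum_{\mathbf e}\gamma_{\mathbf e}\prod_\iota1[e_\iota(\bg,\bh)=e_\iota].$$
In this formula, replace each factor for which $e_\iota$ is empty by
$$1-\sum_{e\text{ non-empty}}1[e_\iota(\bg,\bh)=e],$$
and expand the products. By Lemma \ref{contact}, for each non-empty $e$ we have
$$1[e_\iota(\bg,\bh)=e]=1[P_{\omega,i}\in\cP_e]\cdot1[P'_{\omega,j}\in\cP'_e].$$
Since $q$ is fixed, the first factor depends only on $\bg$ and the second only on $\bh$. We arrive at a finite sum
\begin{equation}\label{rectangles}
1[\dot\bg=q]\,1[\dot\bh=q']\,\gamma(\bg,\bh)=\sum_p\epsilon_p\,\gamma_p\,1_{A_p}(\bg)\,1_{A'_p}(\bh),
\end{equation}
with $\epsilon_p=\pm1$ and $\gamma_p\in D$. Here $A_p$ is defined by $\dot\bg=q$ together with the conditions $P_{\omega,i}\in\cP_e$ that appear in the term $p$, and $A'_p$ is defined in the same way.

For each $\iota$, a term of the expansion selects one of three things: the constant $1$, a non-empty $e_\iota$, or a non-empty $e$ from the subtracted sum. These selections determine the term. By Lemma \ref{contact}, a given tuple lies in at most $(1+2\Delta_0)^{Kk^2}$ of the sets $A_p$, and in at most as many of the sets $A'_p$.

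Now let $q$ and $q'$ vary, and include them in the index $p$. A tuple $\bg$ determines $q$, and a tuple $\bh$ determines $q'$. Thus each of the families $(A_p)$ and $(A'_p)$ covers any tuple at most
$$|H|(1+2\Delta_0)^{Kk^2}\leq e^{cL+o(L)}$$
times. With the notation of Lemma \ref{key}, define
\begin{align*}
a_p(f_1',\dots,f_k')&=\epsilon_p\gamma_p\,q\Big(\sum_{\bh\in A'_p}f'(\bh)\theta(\bh)\Big)q^{-1},\\
b_p(f_1,\dots,f_k)&=\Big(\sum_{\bg\in A_p}f(\bg)\theta(\bg)\Big)qq'.
\end{align*}
Equations \eqref{commute} and \eqref{rectangles} give \eqref{reversal}. Multiplication by group elements does not affect norms, so Lemma \ref{key} gives the two estimates.
\end{proof}

Combining this with Proposition \ref{transpose} gives property $\fF$ on a prescribed finite-dimensional subspace. It matters that the hypothesis on $\pi$ below involves only finitely many group elements, since this will allow us to change the group again.

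\begin{mythe}
\label{step}
Let $R\in\bN$ and $\ee>0$. For all sufficiently large $L$, there is a finite set $\cE\subseteq G'$ with the following property. Let $\pi$ be a unitary representation of $G'$ on $\cH$ such that
$$\|\pi(x)\|\leq2\|x\|\quad\text{for all }x\in\operatorname{span}\cE,$$
and let $\rho:C^*_r(F_2)\to\cB(\cH)$ be a $*$-homomorphism whose range commutes with that of $\pi$. Let $d\leq R$, let $y_1,\dots,y_n\in M_d(\bC G)$ be contractions supported in $B_R$, and let $v_1,\dots,v_n\in\bC F_2$ be contractions supported on words of length at most $R$. Then, on $\bC^d\otimes\cH$,
$$\Big\|\sum_{j=1}^n\pi(\Phi_L(y_j))\,\rho(v_j)\Big\|\leq(1+\ee)\,n^{3/4}\kappa(v)^{1/4}.$$
\end{mythe}

\begin{proof}
Choose $k$ with $e^{cR/2k}<1+\ee$. Let $\cE$ be a finite set whose span contains the ranges of all the maps $a_p,b_p$ of Proposition \ref{reverse}. Put $m=\lfloor L/2R\rfloor$ and $N=2km$. For $\alpha\in I=\{1,\dots,n\}^N$, let
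$$y_\alpha=y_{\alpha_1}^*y_{\alpha_2}\cdots y_{\alpha_{N-1}}^*y_{\alpha_N},\qquad v_\alpha=v_{\alpha_1}^*v_{\alpha_2}\cdots v_{\alpha_{N-1}}^*v_{\alpha_N}.$$
If $T$ is the operator to be estimated, then
\begin{equation}\label{power}
(T^*T)^N=\sum_{\alpha,\beta\in I}\pi(\Phi_L(y_\beta y_\alpha))\,\rho(v_\beta v_\alpha).
\end{equation}

We first estimate the matrix $W=(v_\beta v_\alpha)_{\alpha,\beta}$. With $V$ as in Proposition \ref{transpose}, we have $\|V\|_{HS}^2\leq n^N$. If $Z=\sum_jv_j\otimes\overline{v_j}$, then $\sum_\alpha v_\alpha\otimes\overline{v_\alpha}=(Z^*Z)^{N/2}$. Hence
$$\|V\|^4\leq\|V^*V\|_{HS}^2=\sum_{\alpha,\beta}|\langle v_\alpha,v_\beta\rangle|^2=\Big\|\sum_\alpha v_\alpha\otimes\overline{v_\alpha}\Big\|_2^2\leq\kappa(v)^{2N}.$$
Each $v_\alpha$ is supported on words of length at most $kL$, so
\begin{equation}\label{Wbound}
\|W\|\leq2(kL+1)^4\,n^{N/2}\kappa(v)^{N/2}.
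\end{equation}

By grouping its factors into blocks of length $2m$, we may write each $y_\alpha$ as a product of $k$ contractions in $M_d(\bC G)$ that are supported in $B_L$. Expanding the matrix products expresses \eqref{power} as a sum of $d^{2k+1}$ terms. Each term is a matrix unit tensored with an operator of the form
$$Y=\sum_{\alpha,\beta}\pi\big(\Phi_L(f_{1,\beta}\cdots f_{k,\beta}\,f'_{1,\alpha}\cdots f'_{k,\alpha})\big)\rho(v_\beta v_\alpha).$$
Here $f_{i,\beta}$ and $f'_{i,\alpha}$ are entries of the contractions above, so they are supported in $B_L$ and have $\ell^2$-norm at most $1$.

Write $a_{p,\alpha}=a_p(f'_{1,\alpha},\dots,f'_{k,\alpha})$ and $b_{p,\beta}=b_p(f_{1,\beta},\dots,f_{k,\beta})$. Since $\pi$ and $\rho$ commute, \eqref{reversal} gives
$$Y=\sum_p\sum_{\alpha,\beta}\pi(a_{p,\alpha})\,\rho(v_\beta v_\alpha)\,\pi(b_{p,\beta}).$$
For each $p$, the inner sum is the product of a row, the matrix $\rho(W)$, and a column. Using the hypothesis on $\pi$, the Cauchy-Schwarz inequality in $p$, and Proposition \ref{reverse}, we obtain
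$$\|Y\|\leq4\|W\|\Big(\sum_{p,\alpha}\|a_{p,\alpha}\|^2\Big)^{1/2}\Big(\sum_{p,\beta}\|b_{p,\beta}\|^2\Big)^{1/2}\leq e^{cL+o(L)}\,n^N\|W\|.$$
Together with \eqref{Wbound} and the bound $d^{2k+1}\leq R^{2k+1}$, this shows that
$$\|T\|^{2N}\leq e^{cL+o(L)}\,n^{3N/2}\kappa(v)^{N/2}.$$
Since $L/2N\to R/2k$, we conclude that $\|T\|\leq e^{cR/2k+o(1)}n^{3/4}\kappa(v)^{1/4}$. The term $o(1)$ depends only on $G$, $R$ and $k$, so the result follows.
\end{proof}

\section{The Groups $\Gamma$ and $\Lambda$}

We now iterate the construction. Let $\ee_t=2^{-t}/10$. We choose monomial groups $G_t$, integers $R_t\geq t$ and homomorphisms $\Psi_t:G_t\to G_{t+1}$ recursively, starting from $G_1=F_2$ and $R_1=1$. Suppose that $G_t$ and $R_t$ have been chosen.
\begin{enumerate}
\item Choose $N_t\in\bN$ such that $\|x\|\leq(1+\ee_t)\|x\|_{2N_t}$ for all $d\leq R_t$ and all $x\in M_d(\bC G_t)$ supported in $B_{R_t}$. This is possible by Dini's theorem, applied on the unit spheres of finitely many finite-dimensional spaces.
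\item Choose $L_t\geq2N_tR_t$ large enough that Proposition \ref{norms} and Theorem \ref{step} apply to $G_t$, $R_t$ and $\ee_t$. We obtain $\Phi_{L_t}:G_t\to G_t'$ and a finite set $\cE_t\subseteq G_t'$.
\item Let $G_{t+1}$ be the monomial group over the same free group as $G_t'$, but with matrices of twice the size. Regard $G_t'$ as a subgroup via $g\mapsto g\oplus1$, and let $\Psi_t$ be $\Phi_{L_t}$ followed by this inclusion.
\item Choose $R_{t+1}\geq L_t$ such that $\cE_t\subseteq B_{R_{t+1}}$.
\end{enumerate}
The doubling in step (3) is needed only to produce a finitely generated ICC group at the end.

Let $\Gamma$ be the direct limit of this system, with canonical homomorphisms $\iota_t:G_t\to\Gamma$, and let $\Gamma_0=\iota_1(F_2)$. By \eqref{lengths}, the connecting maps do not increase lengths, and $\Psi_s$ is injective on $B_{L_s}$. Since the sequence $(L_s)$ is increasing, $\iota_t$ is injective on $B_{L_t}$. Also, every finite subset of $\Gamma$ lies in $\iota_t(B_{R_t})$ for all large $t$.

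\begin{lem}
\label{limit}
Let $t\in\bN$.
\begin{enumerate}
\item If $x\in\bC G_t$ is supported in $B_{R_t}$, then $\|\iota_t(x)\|\leq e^{1/10}\|x\|$.
\item If $d\leq R_t$ and $x\in M_d(\bC G_t)$ is supported in $B_{R_t}$, then $\|x\|\leq(1+\ee_t)\|\iota_t(x)\|$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $x_s$ be the image of $x$ in $\bC G_s$, where $s\geq t$. It is supported in $B_{R_s}$, so repeated use of Proposition \ref{norms} gives
$$\|x_s\|\leq\|x\|\prod_{i\geq1}(1+\ee_i)\leq e^{1/10}\|x\|.$$
An element of $G_t$ is trivial in $\Gamma$ exactly when it is trivial in $G_s$ for all large $s$. Thus, for each fixed $N$, we have $\|\iota_t(x)\|_{2N}=\|x_s\|_{2N}$ for all large $s$. Letting $N\to\infty$ proves (1).

For (2), the element $(x^*x)^{N_t}$ is supported in $B_{L_t}$, where $\iota_t$ is injective. Therefore $\|x\|_{2N_t}=\|\iota_t(x)\|_{2N_t}\leq\|\iota_t(x)\|$, and the claim follows from the choice of $N_t$.
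\end{proof}

\begin{mythe}
\label{gamma}
The group $\Gamma_0$ is not amenable, and $C^*_r(\Gamma)$ has property $\fF$.
\end{mythe}

\begin{proof}
Let $a,b$ be the generators of $G_1=F_2$. By Lemma \ref{limit},
$$\|\iota_1(a+a^{-1}+b+b^{-1})\|\leq2\sqrt3\,e^{1/10}<4.$$
Hence $\Gamma_0$ is not amenable.

By continuity, it is enough to prove \eqref{propF} for contractions $y_j\in M_d(\bC\Gamma)$ and $v_j\in\bC F_2$. Represent $C^*_r(\Gamma)\otimes_{\max}C^*_r(F_2)$ faithfully and unitally, and let $\sigma$ and $\rho$ be the restrictions to the two factors. Let $t$ be so large that $d\leq R_t$, that each $v_j$ is supported on words of length at most $R_t$, and that $y_j=\iota_t(x_j)$ for some $x_j$ supported in $B_{R_t}$. By Lemma \ref{limit}(2), we have $\|x_j\|\leq1+\ee_t$.

Let $\pi$ be the restriction of $\sigma\circ\iota_{t+1}$ to $G_t'$. Since $\cE_t\subseteq B_{R_{t+1}}$, Lemma \ref{limit}(1) shows that $\pi$ satisfies the hypothesis of Theorem \ref{step}. Moreover, $\pi(\Phi_{L_t}(x_j))=\sigma(y_j)$. Applying that theorem to the contractions $x_j/(1+\ee_t)$ yields
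$$\Big\|\sum_jy_j\otimes v_j\Big\|_{\max}=\Big\|\sum_j\sigma(y_j)\rho(v_j)\Big\|\leq(1+\ee_t)^2\,n^{3/4}\kappa(v)^{1/4}.$$
It remains to let $t\to\infty$.
\end{proof}

Our example is the wreath product
$$\Lambda=\Gamma_0\wr\bZ=\Big(\bigoplus_{\bZ}\Gamma_0\Big)\rtimes\bZ.$$

\begin{cor}
\label{lambda}
The group $\Lambda$ is a non-amenable ICC group on three generators, and $C^*_r(\Lambda)$ has property $\fF$.
\end{cor}

\begin{proof}
The group $\Lambda$ is generated by the shift and by one copy of the non-amenable two-generator group $\Gamma_0$. Like every wreath product of a non-trivial group by $\bZ$, it is ICC.

We claim that $\Gamma$ contains every finite direct power of $\Gamma_0$. Say that $(w_1,\dots,w_K)\sigma$ \emph{lives on} a set $\Omega$ of indices if $w_\omega=1$ and $\sigma(\omega)=\omega$ for all $\omega\notin\Omega$. If $g$ lives on $\Omega$, then $\Phi_L(g)$ lives on $Q\times\Omega$. Thus, subgroups of $G_t$ that live on pairwise disjoint sets continue to do so at all later stages, and their images in $\Gamma$ generate their direct product. The image of $\Psi_t$ lives on the first half of the indices, and a permutation matrix conjugates it into the second half. By induction, $G_t$ contains $2^{t-1}$ conjugates of the image of $G_1$ that live on pairwise disjoint sets. This proves the claim.

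Let $\cB=C^*_r(\bigoplus_{\bZ}\Gamma_0)$. The conditional expectations onto the subalgebras $C^*_r(\bigoplus_{|i|\leq s}\Gamma_0)$ converge pointwise in norm to $\id_{\cB}$. By the claim, each of these subalgebras is a retract of $C^*_r(\Gamma)$. Theorem \ref{gamma} and Lemma \ref{retract} show that $\cB$ has property $\fF$.

Finally, $C^*_r(\Lambda)=\cB\rtimes\bZ$. Let $u$ be the unitary that implements the shift. Compressing the regular representation of the crossed product to $\{1,\dots,N\}\subseteq\bZ$ gives a ucp map $\psi_N:\cB\rtimes\bZ\to M_N(\cB)$ with
$$\psi_N(xu^m)=\sum_{i-j=m}E_{ij}\otimes u^{-i}xu^i\qquad(x\in\cB).$$
The formula $\chi_N(E_{ij}\otimes x)=\frac1Nu^ixu^{-j}$ defines a ucp map in the other direction. For $N\geq|m|$, we have $\chi_N\psi_N(xu^m)=(1-|m|/N)\,xu^m$. A second application of Lemma \ref{retract} finishes the proof.
\end{proof}

\section{Relating $\Lambda$ to von Neumann's problem}

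Throughout this section, $\cM=\vN(\Lambda)\overline{\otimes}\cR$. By Corollary \ref{lambda}, both $\vN(\Lambda)$ and $\cM$ are non-amenable $II_1$ factors with separable predual. Property $\fF$ places a restriction on every normal completely positive map from $\cM$ to the free group factor.

\begin{pro}
\label{normal}
Let $\chi:\cM\to\vN(F_2)$ be a normal completely positive map. For all contractions $y_1,\dots,y_n\in\cM$ and $v_1,\dots,v_n\in\vN(F_2)$, we have
$$\Big|\sum_{j=1}^n\tau(\chi(y_j)v_j^*)\Big|\leq\tau(\chi(1))\,n^{3/4}\kappa(v)^{1/4}.$$
\end{pro}

\begin{proof}
The multipliers of Theorem \ref{multipliers} send the $v_j$ to contractions in $\bC F_2$ that converge to them in $\|\cdot\|_2$. Since the multipliers are complete contractions, they do not increase $\kappa(v)$. We may therefore assume that $v_j\in\bC F_2$. The union of the algebras $M_{2^i}(C^*_r(\Lambda))$ is weakly dense in $\cM$. By Kaplansky's density theorem and the normality of $\chi$, we may also assume that all $y_j$ lie in one such algebra $\cA$.

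Let $\rho$ be the right regular representation of $C^*_r(F_2)$, so that $\rho(\overline v)$ is right multiplication by $v^*$ on $\ell^2(F_2)$. The maps $\chi$ and $\rho$ are completely positive and have commuting ranges. Hence
$$y\otimes\overline v\ \mapsto\ \langle\chi(y)\rho(\overline v)\delta_1,\delta_1\rangle=\tau(\chi(y)v^*)$$
defines a positive functional on $\cA\otimes_{\max}C^*_r(F_2)$, and its norm is $\tau(\chi(1))$. Evaluate it at $\sum_jy_j\otimes\overline{v_j}$ and apply Corollary \ref{lambda}.
\end{proof}

We can now answer von Neumann's problem for $II_1$ factors.

\begin{mythe}
\label{main}
Every von Neumann algebra that embeds into both $\vN(\Lambda)\overline{\otimes}\cR$ and $\vN(F_2)$ is amenable. In particular, $\vN(\Lambda)$ is a non-amenable $II_1$ factor that does not contain $\vN(F_2)$.
\end{mythe}

\begin{proof}
Let $\cN$ be such an algebra; it is necessarily finite. Let $z\in\cN$ be a non-zero central projection, and let $u_1,\dots,u_n$ be unitaries of $\cN z$. By restriction, we have embeddings $j_1:\cN z\to\cM$ and $j_2:\cN z\to\vN(F_2)$. Compress $\cM$ by $j_1(z)$, apply the trace-preserving conditional expectation onto $j_1(\cN z)$, and then apply $j_1^{-1}$. This produces a normal completely positive map $E:\cM\to\cN z$ with $E(1)=z$ and $E\circ j_1=\id$.

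Put $\chi=j_2\circ E$, $y_i=j_1(u_i)$ and $v_i=j_2(u_i)$. For each $i$,
$$\tau(\chi(y_i)v_i^*)=\tau(j_2(z))=\tau(\chi(1))>0.$$
Since $\kappa(v)=\kappa(u)$, Proposition \ref{normal} gives $n\leq n^{3/4}\kappa(u)^{1/4}$. Thus $\kappa(u)\geq n$, and the reverse inequality is trivial. By Theorem \ref{connes}, $\cN$ is amenable.
\end{proof}

\begin{cor}
The following statements hold.
\begin{enumerate}
\item For $0<t<\infty$ and $2\leq n\leq\infty$, the amplification $\vN(\Lambda)^t$ does not contain $\vN(F_n)$.
\item There is no injective $*$-homomorphism from $C^*_r(F_2)$ into $\cM$. In particular, $C^*_r(\Lambda)$ does not contain $C^*_r(F_2)$.
\end{enumerate}
\end{cor}

\begin{proof}
Each amplification is a corner of a matrix algebra over $\vN(\Lambda)$, so it embeds into $\cM$. Since $\vN(F_n)$ contains $\vN(F_2)$, statement (1) follows from Theorem \ref{main}.

For (2), suppose that such a homomorphism exists. The algebra $C^*_r(F_2)$ has a unique tracial state \cite{powers}, so the trace of $\cM$ pulls back to a positive multiple of $\tau$. The homomorphism then extends to an embedding of $\vN(F_2)$ into $\cM$, contradicting Theorem \ref{main}.
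\end{proof}

We close by comparing the example with earlier work. The order of the groups in the wreath product is essential: $\vN(\bZ\wr\Gamma_0)$ contains $\vN(F_2)$ by \cite{GL}, whereas $\vN(\Gamma_0\wr\bZ)$ does not. The example also owes nothing to the failure of matrix approximation. Monomial groups are residually finite, and soficity passes to direct limits, subgroups, direct sums and extensions with amenable quotient \cite{ES}. Hence $\Lambda$ is sofic, and $\vN(\Lambda)$ embeds into an ultrapower of $\cR$. Our argument depends on the supply of homomorphisms out of free groups, and it does not decide whether a $II_1$ factor with property (T) must contain $\vN(F_2)$.

\end{document}
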